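\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\bigskip\begin{center}{\bf #1}\end{center}\medskip}
\newcommand{\stat}[1]{\bigskip\noindent{\sc #1}\ }
\newcommand{\pf}{\medskip\noindent{\sc Proof.}\ }
\newcommand{\fin}{\hfill$\square$\medskip}

\begin{document}

\begin{center}
{\bf COMPACT LAMINATIONS IN PSEUDOCONVEX BOUNDARIES AND}

{\bf THE CAUCHY--RIEMANN EQUATION IN PROJECTIVE SPACE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\head{Introduction.}

Let $\Omega\neq\PP^n$ be a pseudoconvex domain in complex projective space.
It is Stein (\cite{Fu}, \cite{Ta}), so the equation $\db u=f$ can be solved in $\Omega$ for every $\db$-closed $(0,1)$-form $f$. The difficulty is regularity at the boundary.
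For smooth bounded pseudoconvex domains in $\CC^n$, Kohn \cite{Ko} proved that a solution exists in every Sobolev space $W^s$ when $f$ is smooth up to the boundary. If the boundary is only of class $C^k$, this remains true for $s\le k/2$ (Harrington \cite{Ha}).
Kohn's method requires a strictly plurisubharmonic function near the boundary, and $\PP^n$ offers no obvious one.
When $b\Omega$ is of class $C^2$, Ohsawa and Sibony \cite{OS1} found a bounded plurisubharmonic exhaustion of $\Omega$, from which Cao, Shaw and Wang \cite{CSW} derived estimates in $W^s$ for small $s<1/2$.
Two questions have remained open, and both have been studied in connection with Levi-flat hypersurfaces ({\em cf.} \cite{CS}, \cite{FS}, \cite{Si}). Does $b\Omega$ have a neighborhood carrying a strictly plurisubharmonic function? Do the estimates of higher order hold in $\PP^n$?
The counterexamples known to us either lie in other manifolds (\cite{Oh}) or, like the projective Hartogs triangle (\cite{LS}), do not have Lipschitz boundary.

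In this paper we answer both questions in the negative, for $n\ge4$ and in every finite class of smoothness.
We start from the partial connection that the Lie bracket defines on a normal bundle. Merker \cite{Me} used it, following Tr\'epreau \cite{Tr} and Tumanov \cite{Tu}, to transport CR-extendibility along CR-orbits.
Along a complex curve in a pseudoconvex hypersurface $M$, the same formula gives a connection on $TM/T^cM$ (Proposition 1.1).
We reverse the procedure: we prescribe the connection first, as a flat line bundle near a compact set $K$, and then build a hypersurface through $K$ which has it as its normal connection (Proposition 1.2).
In section 2 we take for $K$ the suspension of the limit set of a Schottky group. The sections needed in the construction are obtained by transporting a single one by all the composed holonomy maps.

Recall that a compact set is {\it laminated by Riemann surfaces} if it is locally a disjoint, continuous family of holomorphic discs.
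Our main result is the following: {\it for every $n\ge4$ and every $k\ge 2$ there is a pseudoconvex domain $\Omega\subset\PP^n$ with $C^k$ boundary such that $b\Omega$ contains a compact lamination by Riemann surfaces and is strictly pseudoconvex elsewhere} (Theorem 3.1).
For this domain, {\it no neighborhood of $b\Omega$ carries a strictly plurisubharmonic function, and there is a $\db$-closed $(0,1)$-form $f$, of class $C^\infty$ near $\overline\Omega$, such that $\db u=f$ has no solution continuous on $\overline\Omega$} (Theorem 3.3).
The domain depends on $k$. We do not settle the case of $C^\infty$ boundaries, nor the dimensions $2$ and $3$.

\medskip
{\bf Remark:}\ The shape of our defining function comes from the worm domain of Diederich and Forn{\ae}ss \cite{DF}. The form of the normal connection is D'Angelo's form, whose role in boundary regularity was discovered by Boas and Straube \cite{BS}.
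Suspensions, and the use of Poincar\'e series on laminations, are classical (\cite{Gh}, \cite{De}).
That high powers of a positive bundle have leafwise holomorphic sections of any finite transverse smoothness was shown for Levi-flat manifolds by Ohsawa and Sibony \cite{OS2}. Lemma 2.4 is an explicit statement of the same kind.

\head{\S 1. Flat partial connections and pseudoconvex hypersurfaces.}

By a {\it flat bundle} $N$ on a complex manifold we mean a real line bundle given by an open covering $(U_\alpha)$ and positive, locally constant transition functions $c_{\alpha\beta}$.
A section is a family of functions with $u_\alpha=c_{\alpha\beta}u_\beta$; complex values are allowed. The bundle $N^\theta$, $\theta\in\mathbf R$, has transition functions $c_{\alpha\beta}^\theta$.
Since the $c_{\alpha\beta}$ are locally constant, it makes sense to say that a real section is positive, or plurisubharmonic. If $H$ is a positive section, the forms $\db\log H$ and $\partial\db\log H$ are globally defined.
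We write $\LL u(\xi)=\sum u_{z_j\bar z_k}\xi_j\bar\xi_k$ for the Levi form.

The first proposition identifies the bundle $N$ geometrically. The formula for the connection is that of \cite{Me}, Proposition 1.1.

\stat{Proposition 1.1.}{\it Let $\rho$ be a plurisubharmonic section of $N$ of class $C^2$, with $d\rho\ne0$ on $M=\{\rho=0\}$, and let $L\subset M$ be a complex curve. For $C^1$ vector fields $Y$ and $T$ on $M$, with $Y$ a section of $T^cM$ tangent to $L$, put
$$\nabla_YT=[Y,T]\ \ \mathrm{mod}\ T^cM\qquad\mbox{along }L.$$
Then $T\mapsto(d^c\rho_\alpha(T))$ identifies $TM/T^cM$ with $N$, and $\nabla$ with the flat connection of $N$ along $L$.}

\pf The form $\vartheta=d^c\rho_\alpha$ restricted to $M$ has kernel $T^cM$, which gives the identification of bundles.
The form $\LL\rho_\alpha$ is semidefinite and vanishes on $TL$. So $TL$ lies in its kernel, and $d\vartheta(Y,T)=0$ along $L$. Since $\vartheta(Y)=0$ on $M$, Cartan's formula gives $\vartheta([Y,T])=Y(\vartheta(T))$. \fin

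We now go from the bundle to the hypersurface.
Let $S\subset\PP^n$, $n\ge4$, be a projective surface. Let $K$ be a compact subset of the regular part of $S$, of Lebesgue measure zero in $S$.
Choose homogeneous polynomials $F_1,\dots,F_r$, of one degree $e$, which generate the ideal sheaf of $S$.
All estimates below are meant in a finite number of relatively compact charts covering $K$.

\stat{Proposition 1.2.}{\it Let $l\ge 2n$, and let $N$ be a flat bundle on a neighborhood of $K$ in $S$. Suppose that on this neighborhood there are $C^l$ sections $\tau$ of $N^{1/4}$ and $s_1,\dots,s_m$ of $N\otimes\mathcal O(-2e-1)$ such that

{\rm(i)} $\tau\ge0$ is plurisubharmonic and vanishes exactly on $K$, and its derivatives of order $\le l$ are $O(\tau^{1-1/(2l)})$;

{\rm(ii)} the $s_\mu$ have no common zero on $K$, and the $\db s_\mu$ and their first derivatives are $O(\tau^2)$.

\noindent Then $K$ has arbitrarily small neighborhoods $U$ in $\PP^n$ such that $N$ extends to a neighborhood of $\overline U$ and has there

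{\rm(a)} a positive $C^\infty$ section $H_0$ with $\log H_0$ strictly plurisubharmonic;

{\rm(b)} a plurisubharmonic $C^l$ section $\rho$, strictly plurisubharmonic outside $K$, with $\rho=0$ on $K$, $\rho>0$ on $bU$, and $d\rho\neq0$ on $U\cap\{\rho=0\}$.}

\pf Let $\pi$ be a smooth retraction of a neighborhood of $K$ in $\PP^n$ onto its intersection with $S$, and extend $N$ by pulling back.
We use holomorphic coordinates $(x,v)\in\CC^2\times\CC^{n-2}$ in which $S=\{v=0\}$, and split tangent vectors accordingly, $\xi=(\xi',\xi'')$.
Homogeneous coordinates are denoted by $Z$. Neighborhoods of $K$ are shrunk as needed.
The section $\rho$ will be the sum of three terms, constructed after a metric has been chosen.

\smallskip
{\it The metric.} The formula $H=\big(\sum|s_\mu|^2\big)^{1/2}\,\|Z\|^{2e+1}$ defines a positive $C^l$ section of $N$ on $S$ near $K$.
By (ii), the $2$-jet of each $s_\mu$ at a point of $K$ is that of a holomorphic section. So the Levi form of $\log\sum|s_\mu|^2$ is nonnegative at such a point.
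Hence $\log H-e\log\|Z\|^2$ is strictly plurisubharmonic on $S$ near $K$.

Put $R=\sum|F_i|^2/\|Z\|^{2e}$. Along $S$, the Levi form of $R$ is semidefinite with kernel $TS$. So if $\widetilde H=(H\circ\pi)e^{AR}$ with $A$ large, then
$$\varphi=\log\widetilde H-e\log\|Z\|^2$$
is strictly plurisubharmonic near $K$ in $\PP^n$. The same is then true of $\log\widetilde H$, and a smooth approximation $H_0$ of $\widetilde H$ in the $C^2$ norm gives (a).

\smallskip
{\it The normal term.} Let $Q=\widetilde HR$, a section of $N$. In a chart $Q=e^\varphi\sum|F_i|^2$, and
$$\LL Q(\xi)=e^\varphi\Big(\LL\varphi(\xi)\sum|F_i|^2+\sum|\partial F_i(\xi)+F_i\,\partial\varphi(\xi)|^2\Big).$$
The first term in the bracket is at least $c|v|^2|\xi|^2$. The second is nonnegative, and is also at least $c|\xi''|^2-C|v|^2|\xi|^2$. Using only a small multiple of the second term, we get
\begin{equation}\label{Q}
\LL Q(\xi)\ge c\,(|v|^2|\xi'|^2+|\xi''|^2).
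\end{equation}

{\it The tangential term.} Let $0<\eta\le1/2$ and $p=4(1-\eta)$, so that $2\le p<4$. Then $q=\tau^pH^\eta$ is a section of $N$ on $S$.
By (i), its derivatives of order $\le l$ outside $K$ are $O(\tau^{p-1/2})$. Since $\tau$ is Lipschitz, they are $o(\mathrm{dist}(\cdot,K))$. So $q$ is of class $C^l$. Moreover, as we approach $K$,
\begin{equation}\label{small}
|\nabla q|+|\nabla^2q|=o(\sqrt q),\qquad \tau^2=o(\sqrt q).
\end{equation}
Write $q=\tau^pP^{1-p}$ with $P=H^{-\kappa}$ and $\kappa=\eta/(p-1)$. We have
$$-\LL P(\xi')/P=\kappa\big(\LL\log H(\xi')-\kappa|\partial\log H(\xi')|^2\big),$$
and we fix $\eta$ so small that this form is positive definite near $K$.
The function $(a,b)\mapsto a^pb^{1-p}$ is convex and is increasing in $a$, and $\tau$ is plurisubharmonic. Therefore
$$\LL q(\xi')\ge-(p-1)\,q\,\LL P(\xi')/P\ge c\,q\,|\xi'|^2.$$

Put $\tilde q=q\circ\pi$ and
$$\BB(\xi)=(\tilde q+|v|^2)|\xi'|^2+|\xi''|^2 .$$
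This form is positive definite outside $K$.
Since $\pi(x,0)=x$, the derivatives of $\pi(x,v)-x$ with respect to $x$ are $O(|v|)$. By the chain rule, $\LL\tilde q(\xi)$ differs from $(\LL q)_{\pi(x,v)}(\xi')$ by at most
$$C\,\big((|\nabla q|+|\nabla^2q|)\circ\pi\big)\,\big(|v||\xi'|^2+|\xi'||\xi''|+|\xi''|^2\big).$$
By (\ref{small}) this is $o(1)\BB(\xi)$. Together with (\ref{Q}), we obtain near $K$
\begin{equation}\label{pos}
\LL(\tilde q+Q)\ge c\,\BB .
\end{equation}

{\it The linear term.} Extend the $s_\mu$ to $C^l$ sections near $K$ in $\PP^n$.
Let $w_1,\dots,w_J$ be the sections $s_\mu Z^IF_i$ of $N$, where $|I|=e+1$. They vanish on $S$. At each point of $S$ near $K$ their differentials are $(1,0)$-forms and span the conormal space of $S$, which has complex dimension $n-2\ge2$.
Thus the pairs $(x,a)\in S\times\CC^J$, with $x$ near $K$ and $\sum a_\nu dw_\nu(x)=0$, form a $C^1$ vector bundle whose total space has real dimension at most $2J$.
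The part lying over $K$ has measure zero, and so has its image in $\CC^J$. We can therefore choose $w=\sum a_\nu w_\nu$ with $dw\neq0$ at every point of $K$.

In a chart,
$$w=\sum_\beta b_\beta(x)v_\beta+g(x,v).$$
Here the $b_\beta$ are combinations of the $s_\mu|_S$ with holomorphic coefficients, and $g$ is a $C^l$ function which vanishes on $\{v=0\}$ together with $dg$. As $l\ge4$, Taylor's formula gives
$$|\LL g(\xi)|\le C(|v|^2|\xi'|^2+|\xi''|^2).$$
By (ii), the Levi form of $b_\beta v_\beta$ is at most $C\tau(x)^2(|v||\xi'|^2+|\xi'||\xi''|)$ in modulus. Since $\tau$ is Lipschitz, (\ref{small}) gives $\tau(x)^2\le C(\sqrt{\tilde q}+|v|^2)$. Hence
\begin{equation}\label{lin}
|\LL(\mathrm{Re}\,w)|\le C\,\BB .
\end{equation}

{\it Conclusion.} Fix a neighborhood $U$ of $K$ such that all the above holds near $\overline U$, and put
$$\rho=\tilde q+Q+\delta\,\mathrm{Re}\,w,\qquad\delta>0.$$
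For small $\delta$, (\ref{pos}) and (\ref{lin}) give $\LL\rho\ge\frac c2\BB$. Also $\rho>0$ on $bU$, because $\tilde q+Q$ is positive outside $K$.
On $K$ we have $\rho=0$ and $d\rho=\delta\,d(\mathrm{Re}\,w)\ne0$.
On $U\setminus K$, the set $\{\rho=0\}$ is the level $1/\delta$ of $-\mathrm{Re}\,w/(\tilde q+Q)$, which is a single-valued $C^l$ function. Since $l\ge2n$, Sard's theorem lets us choose $\delta$ so that this level is regular. \fin

It remains to find a set $K$ containing complex curves, and a bundle $N$, to which Proposition 1.2 applies.

\head{\S 2. Application to a Schottky lamination.}

Fix $\eps=10^{-3}$. Consider four letters $a$, forming two pairs $\{a,a^{-1}\}$. Attach to them the four points $p_a\in\{\pm1,\pm\sqrt{-1}\}$, with $p_{a^{-1}}=-p_a$, the discs $D_a=\{|\zeta-p_a|<\eps\}$, and the M\"obius maps
$$a(\zeta)=p_a+\frac{\eps^2}{\zeta-p_{a^{-1}}}.$$
The map $a$ sends the exterior of $\overline D_{a^{-1}}$ onto $D_a$, and its inverse is the map attached to $a^{-1}$.
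If $x$ and $y$ are distinct points in the union of the three closed discs other than $\overline D_{a^{-1}}$, then
\begin{equation}\label{dist}
\frac{\eps^2}5\le\frac{|ax-ay|}{|x-y|}=\frac{\eps^2}{|x-p_{a^{-1}}|\,|y-p_{a^{-1}}|}\le\eps^2 .
\end{equation}

These maps generate a classical Schottky group $\Gamma$, free of rank two. We write $|\gamma|$ for the length of the reduced word $\gamma$. There are $4\cdot3^{m-1}$ words of length $m\ge1$.
Put $\Delta_1=\bigcup D_a$, let $\sigma:\Delta_1\to\PP^1$ be equal to $a^{-1}$ on $D_a$, and put $\Delta_{m+1}=\sigma^{-1}(\Delta_m)$.
The set $\Delta_m$ consists of $4\cdot3^{m-1}$ discs of radius at most $\eps^{2m-1}$, and $\overline\Delta_{m+1}\subset\Delta_m$. For $m\ge2$, every letter maps $\Delta_m$ into $\Delta_{m-1}$.

We recall the standard facts. The limit set $\Lambda=\bigcap\Delta_m$ is a Cantor set of area zero, in which every orbit is dense. The group acts freely and properly on the connected open set $W=\PP^1\setminus\Lambda$. The compact set $W_0=\PP^1\setminus\Delta_1$ meets every orbit in $W$, and $C=W/\Gamma$ is a compact Riemann surface.

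\stat{Lemma 2.1.}{\it For $z$ in a compact subset of $W$ and $\gamma\in\Gamma$ we have, in the spherical metric,
$$\|\gamma'(z)\|\le C_0\,\eps^{2|\gamma|},\qquad \mathrm{dist}(\gamma z,\Lambda)\ge C_0^{-1}(\eps^2/5)^{|\gamma|}.$$}

\pf Finitely many translates of $W_0$ cover the compact set, so we may take $z\in W_0$.
The first letter $b$ that acts sends $z$ into $\overline D_b$, at a distance from $\Lambda$ which is bounded below.
Each subsequent letter $a$ acts on a closed disc other than $\overline D_{a^{-1}}$, so (\ref{dist}) applies to it. This gives the first inequality.
It also gives the second, because $\Lambda\cap D_a=a(\Lambda\setminus D_{a^{-1}})$ and the other points of $\Lambda$ are at Euclidean distance at least $1$ from $D_a$. \fin

Let $\Gamma$ act diagonally on pairs $(z,\zeta)$, and put
$$\Sigma=(W\times\PP^1)/\Gamma,\qquad K=(W\times\Lambda)/\Gamma .$$
The surface $\Sigma$ is a $\PP^1$-bundle over $C$, hence is projective.
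The set $K$ is compact and has measure zero in $\Sigma$. It is laminated by the images of the curves $W\times\{\zeta\}$, $\zeta\in\Lambda$, and each of these leaves is dense in $K$.
We denote by $\omega_C$ the pull-back to $\Sigma$ of the canonical bundle of $C$.

\stat{Lemma 2.2.}{\it For $n\ge4$ there is a holomorphic map $\Sigma\to\PP^n$ which sends a neighborhood of $K$ biholomorphically onto an open subset of the regular part of the image surface $S$. For every $e\ge1$ there is $d\ge1$ such that $\omega_C^{d}\otimes\mathcal O(-2e-1)$ is generated by holomorphic sections on a neighborhood of $K$.}

\pf Embed $\Sigma$ in $\PP^5$. The secant lines of $\Sigma$ are swept out by a $\PP^1$-bundle over $(\Sigma\times\Sigma)\setminus\mathrm{diagonal}$, which has complex dimension $5$.
Since $K$ has measure zero, the lines joining a point of $K$ to another point of $\Sigma$ cover a set of measure zero in $\PP^5$. So do the tangent planes of $\Sigma$.
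Project to $\PP^4$ from a point outside these two sets. The projection is an immersion at each point of $K$, and no other point of $\Sigma$ has the same image as that point. Composing with a linear embedding $\PP^4\subset\PP^n$ gives the required map.

The set $\{z=\zeta\}$ defines a section $\Sigma_0$ of $\Sigma\to C$ which is disjoint from $K$. The Picard group of $\Sigma$ is generated by $\Sigma_0$ and by the Picard group of $C$ (\cite{Hs}, V.2.3).
Hence $\mathcal O(2e+1)$ is isomorphic on $\Sigma\setminus\Sigma_0$ to the pull-back of a line bundle $B$ on $C$. As $C$ has genus two, it suffices to take $d$ large compared with $\deg B$. \fin

From now on we identify $\Sigma$ and $S$ near $K$.

We next prescribe the parallel translation. For $\zeta\in\Delta_1$ put
$$c(a,\zeta)=\eps^{-2}\ \mbox{ if }\zeta\in D_{a^{-1}},\qquad c(a,\zeta)=\eps^2\ \mbox{ otherwise.}$$
Near $\Lambda$ we have $c(a^{-1},a\zeta)\,c(a,\zeta)=1$. So the rule $c(\gamma a,\zeta)=c(\gamma,a\zeta)\,c(a,\zeta)$ defines a cocycle, and each $c(\gamma,\cdot)$ is locally constant on a neighborhood of $\Lambda$.

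Cover $C$ by finitely many small discs and lift them to $W$. The resulting charts of $\Sigma$ are glued by finitely many elements of $\Gamma$.
So for every integer $j\ge1$ the functions $c(\gamma,\cdot)^j$ define a flat bundle $N_j$ on a neighborhood of $K$. A function $u(z,\zeta)$ defines a section of $N_j$ near $K$ as soon as
$$u(az,a\zeta)=c(a,\zeta)^j\,u(z,\zeta)$$
for every letter $a$ and all $\zeta$ close to $\Lambda$.

Fix $l\ge2$, and a function $\chi\in C_c^\infty(\Delta_1)$ with $0\le\chi\le1$ and $\chi=1$ on $\Delta_2$.

\stat{Lemma 2.3.}{\it For all large $j$, the bundle $N_j^{1/4}$ has a $C^l$ section $\tau=\tau(\zeta)$ which satisfies condition {\rm(i)} of Proposition 1.2. On $\Delta_m\setminus\Delta_{m+1}$, $m\ge2$, it is comparable to $\eps^{jm/2}$, with constants independent of $m$.}

\pf There is a smooth subharmonic function $h\ge0$ on $\CC$ which vanishes near $\Lambda$, and is positive and strictly subharmonic on $\overline\Delta_2\setminus\Delta_3$.
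Indeed, for each point of this compact set, Runge's theorem gives a polynomial $P$ with $|P|<1$ on $\Lambda$, and with $|P|>1$ and $P'\ne0$ at that point.
Take for $h$ a finite sum of functions $\psi(|P|^2)$, where $\psi$ is smooth, vanishes on $(-\infty,1]$ and is strictly convex on $(1,\infty)$. Choose $m_1\geq 3$ with $h=0$ on $\Delta_{m_1}$.

Put $\lambda=\eps^{-j/2}$ and
$$\tau=\sum_{\mu\ge0}\lambda^{-\mu}\,(\chi h)\circ\sigma^\mu .$$
The term of index $\mu$ is smooth with compact support in $\Delta_{\mu+1}$, and is extended by zero.
There is a constant $B$, depending only on $l$, such that $\|g\circ\sigma\|_{C^l}\le B\|g\|_{C^l}$ for $g\in C_c^\infty(\Delta_1)$. So this term has $C^l$ norm $O((B/\lambda)^\mu)$.
Take $j$ so large that $\lambda^{1/(2l)}> B$. Then the series converges in $C^l$, and $\tau$ vanishes on $\Lambda$ with its derivatives.
Near $\Lambda$ we have $\tau=\lambda^{-1}\tau\circ\sigma$, which says that $\tau(a\zeta)=c(a,\zeta)^{j/4}\tau(\zeta)$.

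Let $\zeta\in\Delta_m\setminus\Delta_{m+1}$ with $m\ge2$. Only the terms with $m-m_1<\mu\le m-1$ can be nonzero near $\zeta$. Since $\sigma^{m-2}\zeta\in\Delta_2\setminus\Delta_3$, the term of index $m-2$ is at least $c\lambda^{-m}$.
Thus $\tau(\zeta)$ is comparable to $\lambda^{-m}$, and the derivatives of order $\le l$ are $O((B/\lambda)^m)=O(\tau^{1-1/(2l)})$.

Finally, the terms with $\mu\le m-2$ are subharmonic near $\zeta$, because $\chi=1$ on $\Delta_2$. By (\ref{dist}), $|\sigma'|\le5\eps^{-2}$ on $\Delta_2$. So the Laplacian at $\zeta$ of the sum of the terms of indices $m-2$ and $m-1$ is at least
$$\lambda^{-(m-2)}\,|(\sigma^{m-2})'(\zeta)|^2\,(c_1-C_1/\lambda),$$
where $c_1>0$ and $C_1$ depend only on $h$ and $\chi$. This is positive for large $j$. Hence $\tau$ is subharmonic on $\Delta_2$. \fin

\stat{Lemma 2.4.}{\it Let $d\ge1$ and $j=4i+d$. For all large $i$, the bundle $N_j\otimes\omega_C^{-d}$ has finitely many $C^l$ sections $s$ near $K$, without common zero on $K$, such that $\db s$ and its first derivatives are $O(\eps^{jm})$ for $\zeta\in\Delta_m$, uniformly in $m$.}

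\pf {\it The multipliers.} For a letter $a$ put
$$E_a(\zeta)=\chi(\zeta)\,\chi(a\zeta)\,\big(a'(\zeta)/c(a,\zeta)\big)^j .$$
This is a smooth function with compact support in $\Delta_1\cap a^{-1}(\Delta_1)$. On that set $|a'/c(a,\cdot)|\le5$: apply (\ref{dist}) to $a$ if $\zeta\notin D_{a^{-1}}$, and to $a^{-1}$ otherwise.
Put $E_1=1$, and define $E_\gamma$ along reduced words by
\begin{equation}\label{coc}
E_{\gamma a}(\zeta)=E_\gamma(a\zeta)\,E_a(\zeta).
\end{equation}
For $\zeta\in\Delta_3$ we have $E_{a^{-1}}(a\zeta)E_a(\zeta)=1$. So for such $\zeta$, (\ref{coc}) holds for all $\gamma$ and $a$, whether or not $\gamma a$ is reduced.

Clearly $|E_\gamma|\le5^{j|\gamma|}$. Leibniz' rule gives $\|E_{\gamma a}\|_{C^l}\le C j^l5^j\|E_\gamma\|_{C^l}$ for reduced words, with $C$ independent of $j$ and $\gamma$. Hence for large $j$
\begin{equation}\label{E}
\|E_\gamma\|_{C^l}\le6^{j|\gamma|}.
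\end{equation}
If $|\gamma|\le m-2$, the successive images of $\Delta_m$ under the letters of $\gamma$ all lie in $\Delta_2$. In that case $E_\gamma$ is holomorphic on $\Delta_m$.

\smallskip
{\it The series.} Choose eight distinct points $\alpha_\nu\in\Lambda$ and put
$$\Phi=\frac{dz^4}{\prod_{\nu=1}^8(z-\alpha_\nu)},\qquad u=\frac1{z-\alpha_1}.$$
The differential $\Phi$ is holomorphic and has no zero on $W$, the point $\infty$ included. Its spherical norm is $O(1/\mathrm{dist}(\cdot,\Lambda))$. By Lemma 2.1, on compact subsets of $W$,
\begin{equation}\label{Phi}
\|\gamma^*\Phi\|\le C(5\eps^6)^{|\gamma|},\qquad|u\circ\gamma|\le C(5\eps^{-2})^{|\gamma|}.
\end{equation}
We can therefore fix $m_0$, independent of $i$, such that
\begin{equation}\label{m0}
5^{4|\gamma|}\,\|\gamma^*\Phi\|\le2^{-|\gamma|}\,\|\Phi\|\qquad\mbox{on }W_0,\ \mbox{ for }|\gamma|>m_0 .
\end{equation}
Let $n_0$ be the number of words with $0<|\gamma|\le m_0$. For a polynomial $f$ in $u$ of degree at most $n_0$, put
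$$s_f(z,\zeta)=\Big(\frac{(z-\zeta)^2}{dz}\Big)^{j}\ \sum_{\gamma\in\Gamma}E_\gamma(\zeta)\ \gamma^*(f\,\Phi^i)(z).$$
Each term is a differential of degree $4i-j=-d$, holomorphic in $z\in W$.

By (\ref{E}), (\ref{Phi}) and Cauchy's estimates in $z$, the sum of the $C^l$ norms of the terms with $|\gamma|=m$ is $O(\beta^m)$ on compact subsets of $W\times\Delta_1$, where
$$\beta=3\cdot6^d\,(5\eps^{-2})^{n_0}\,(5\cdot6^4\eps^6)^i .$$
The implied constant depends on $i$ and $f$ but not on $m$. Since $5\cdot6^4\eps^2<1$, we have $\beta\le\eps^{4i+d}=\eps^j$ for large $i$.
So the series converges in $C^l$. On $W\times\Delta_m$ the terms with $|\gamma|\le m-2$ are holomorphic, and the stated bound for $\db s_f$ follows.

Let $\zeta\in\Delta_3$. Using $(az-a\zeta)^2=a'(z)a'(\zeta)(z-\zeta)^2$ and (\ref{coc}), and reindexing the sum by $\gamma a$, we find that the pull-back of $s_f$ by $(z,\zeta)\mapsto(az,a\zeta)$ is
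$$\frac{a'(\zeta)^j}{E_a(\zeta)}\,s_f=c(a,\zeta)^j\,s_f .$$
Thus $s_f$ is a section of $N_j\otimes\omega_C^{-d}$ near $K$.

\smallskip
{\it No common zero.} Every point of $K$ is represented by a pair $(z_0,\zeta_0)\in W_0\times\Lambda$. Take
$$f=\prod_{0<|\gamma|\le m_0}\frac{u-u(\gamma z_0)}{u(z_0)-u(\gamma z_0)} .$$
Since $\Gamma$ acts freely on $W$ and $W_0$ is compact, the coefficients of $f$ are bounded independently of $z_0$ and $i$.
At $(z_0,\zeta_0)$, the term $\gamma=1$ of $s_f$ is nonzero, and the terms with $0<|\gamma|\le m_0$ vanish.
By (\ref{Phi}), (\ref{m0}) and the bound $|E_\gamma|\le5^{j|\gamma|}$, the ratio of the sum of the other terms to the term $\gamma=1$ has modulus at most
$$C\sum_{m>m_0}\Big(3\cdot5^d\,(5\eps^{-2})^{n_0}\,2^{-i}\Big)^m,$$
with $C$ independent of $z_0$, $\zeta_0$ and $i$. For large $i$ this is less than $1$, so $s_f(z_0,\zeta_0)\ne0$.
As $s_f$ is linear in $f$, the sections corresponding to $f=1,u,\dots,u^{n_0}$ have no common zero on $K$. \fin

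\head{\S 3. Leaves in the boundary and the Cauchy--Riemann equation.}

In this section $n\ge4$, and $K\subset\PP^n$ is the lamination of section 2. We can now prove the main result.

\stat{Theorem 3.1.}{\it For every $k\ge2$ and every neighborhood $V$ of $K$ in $\PP^n$, there is a pseudoconvex domain $\Omega$, relatively compact in $V$ and with boundary of class $C^k$, such that $K\subset b\Omega$ and $b\Omega$ is strictly pseudoconvex at every point outside $K$.}

\pf Put $l=\max(k,2n)$. Let $S$ be the surface of Lemma 2.2. Choose $e$ such that the ideal sheaf of $S$ is generated by polynomials of degree $e$, and then choose $d$ as in Lemma 2.2.
Take $j=4i+d$ so large that Lemmas 2.3 and 2.4 both apply, and put $N=N_j$.

Lemma 2.3 provides $\tau$. Multiply the sections of Lemma 2.4 by finitely many holomorphic sections which generate $\omega_C^d\otimes\mathcal O(-2e-1)$ near $K$.
We obtain sections $s_\mu$ of $N\otimes\mathcal O(-2e-1)$ without common zero on $K$. The $\db s_\mu$ and their first derivatives vanish on $K$, and on $\Delta_m\setminus\Delta_{m+1}$ they are $O(\eps^{jm})=O(\tau^2)$.

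So Proposition 1.2 applies, with $\overline U\subset V$. The set $U\cap\{\rho<0\}$ is relatively compact in $U$. Its boundary is a pseudoconvex $C^l$ hypersurface which contains $K$ and is strictly pseudoconvex outside $K$.
Since $K$ is the closure of a leaf, it is connected. Hence it lies in the boundary of one connected component $\Omega$ of this set. \fin

By Proposition 1.1, parallel translation in $Tb\Omega/T^cb\Omega$ along the leaves of $K$ is given by the cocycle $c(\gamma,\zeta)^j$ that we prescribed. The form $f$ of Theorem 3.3 below is, up to sign, the $(0,1)$ part of the form of this connection in the frame $H_0$.

\stat{Lemma 3.2.}{\rm(a)} {\it A continuous real function on $K$ which is subharmonic along the leaves is constant.}

{\rm(b)} {\it Let $B\subset\PP^n$ be open. If $G$ is continuous on $\overline\Omega\cap B$ and holomorphic on $\Omega\cap B$, then $G$ is holomorphic along the leaves of $K$ in $B$.}

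\pf The function in (a) attains its maximum. It is constant on the leaf through a point of maximum, and this leaf is dense.

For (b), take a small disc in a leaf. In a holomorphic chart, its translates by small positive multiples of a fixed inward vector lie in $\Omega$. So on this disc $G$ is a uniform limit of holomorphic functions. \fin

\stat{Theorem 3.3.}{\it Let $\Omega$ be the domain constructed in Theorem 3.1. Then

{\rm(a)} no neighborhood of $b\Omega$ carries a strictly plurisubharmonic function of class $C^2$, and $\overline\Omega$ has no Stein neighborhood;

{\rm(b)} there is a $\db$-closed $(0,1)$-form $f$, of class $C^\infty$ on a neighborhood of $\overline\Omega$, such that the equation $\db u=f$ in $\Omega$ has no solution $u\in C(\overline\Omega)$, and hence no solution in $W^s(\Omega)$ for any $s>n$;

{\rm(c)} every function continuous on $\overline\Omega$ and holomorphic in $\Omega$ is constant on $K$, and every function holomorphic on a connected neighborhood of $\overline\Omega$ is constant.}

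\pf By Lemma 3.2 (a), a $C^2$ plurisubharmonic function near $K$ is constant along the leaves, so it is not strictly plurisubharmonic. This proves (a).

For (b), let $H_0$ be the section given by Proposition 1.2 (a), and put $f=\db\log H_0$. This form is globally defined, smooth and $\db$-closed near $\overline U\supset\overline\Omega$.
Suppose that $\db u=f$ with $u\in C(\overline\Omega)$. In each chart of $N$, the function $G=\log H_0-u$ is holomorphic in $\Omega$ and continuous up to the boundary.
By Lemma 3.2 (b) it is holomorphic along the leaves. Hence $\mathrm{Re}\,u=\log H_0-\mathrm{Re}\,G$ is strictly subharmonic along them.
But $\mathrm{Re}\,u$ is single-valued and continuous on $K$, so it is constant by Lemma 3.2 (a). This is a contradiction.
The last assertion of (b) follows from Sobolev's embedding theorem.

The first assertion of (c) follows from the two parts of Lemma 3.2.
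Now let $g$ be holomorphic near $K$, and let $Y$ be a holomorphic vector field on $\PP^n$. By Lemma 3.2 (a), $Yg$ is constant on $K$, so it is zero on $K$ if $Y$ has a zero there.
The fields which vanish at a given point of $\PP^n$ span the tangent space at every other point. Therefore $dg=0$ on $K$.
Applying this to the functions $Y_1\cdots Y_mg$, we see that all derivatives of $g$ of positive order vanish on $K$. So $g$ is constant on the connected component of its domain that contains $K$. \fin

\end{document}
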